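\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{tikz}
\usepackage[colorlinks=true,allcolors=blue!50!black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Almost Tight Bounds for Online\\ Perfect Matching Maintenance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In perfect matching maintenance, the edge costs of an $n$-vertex graph change over time, and an online algorithm must hold a perfect matching, paying for the edges that it holds and for the edges that it changes.
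Gupta, Talwar, and Wieder showed that the problem is NP-hard to approximate within $n^{1-\varepsilon}$, but this says nothing about online algorithms with unlimited computation.
We prove that the randomized competitive ratio against an oblivious adversary is $n^{1\pm o(1)}$: it is at most $8n\ln(2n)$ and at least $n/\exp(O((\ln n)^{2/3}(\ln\ln n)^{1/3}))$.
The ratio is also $n^{1\pm o(1)}$ for the recourse of maintaining a maximum matching under edge updates or vertex arrivals.
In particular, there are arrival sequences with offline recourse $O(n)$ on which every online algorithm needs $n^{2-o(1)}$ changes.
For bipartite graphs we rule out the ratio $O(n^{1/2-\varepsilon})$ in all three models.
The main lower bound stores a random word of a tensor code in the offline matching and rewires the graph so that one unknown bit after another becomes expensive to flip, while each rewiring is cheap on average.
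\end{abstract}

\section{Introduction}\label{sec:intro}

Gupta, Talwar, and Wieder~\cite{GTW14} proposed a model for combinatorial problems that must be solved repeatedly while their costs drift.
In each step an online algorithm learns the current costs of the elements and chooses a feasible solution.
It pays for that solution and for the elements in which it differs from the previous one.
When the feasible solutions are the bases of a matroid, they gave a randomized algorithm with polylogarithmic competitive ratio.
When the feasible solutions are the perfect matchings of an $n$-vertex graph, they called the problem \emph{perfect matching maintenance} and showed that, even offline, it is NP-hard to approximate within $n^{1-\varepsilon}$ for any $\varepsilon>0$.

\paragraph{Changing costs.}
Bampis, Escoffier, Lampis, and Paschos~\cite{BELP18} extended the hardness to bipartite graphs, answering a question of~\cite{GTW14}.
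These results leave open whether the obstacle is only computational.
The competitive ratio is usually defined without a bound on running time, and in that sense little was known.
Perfect matching maintenance is a metrical task system with $n^{O(n)}$ states and aspect ratio $O(n)$, so the algorithm of Borodin, Linial, and Saks~\cite{BLS92} for uniform metrics is $O(n^2\log n)$-competitive.
The problem contains paging, which gives a lower bound of $\Omega(\log n)$~\cite{FKL91}.
We know of no larger unconditional lower bound against an oblivious adversary.

\paragraph{Changing graphs.}
The same question arises for the \emph{recourse} of a dynamic matching, the number of changes made to it as the graph changes.
Growing a path at both ends forces $\Omega(n)$ changes per update on every algorithm that keeps a maximum matching, but an offline solution pays as much on this input.
Bhattacharya, Buchbinder, Levin, and Saranurak~\cite{BBLS23} advocated comparing the recourse with the offline optimum on the same input.
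They maintain a $(1-\varepsilon)$-approximate bipartite matching with $O(\varepsilon^{-4}\log n\log(n/\varepsilon))$-competitive recourse.
Feldman, Kehne, Levin, and Sarkar~\cite{FKLS26} maintain a constant-factor approximation in general graphs with $O(\log n)$-competitive recourse.
For exact matchings, Bernstein, Holm, and Rotenberg~\cite{BHR19} showed that $O(\log^2n)$ changes per arrival suffice when the graph is bipartite and the vertices of one side arrive online.
It is natural to hope for an exact algorithm that is polylogarithmically competitive in general.
We show that none exists.

\subsection{Our results}

We find the competitive ratio up to a factor $n^{o(1)}$ in three models, defined in Section~\ref{sec:prelim}: perfect matching maintenance, maximum matching under edge updates, and maximum matching under vertex arrivals.
The lower bounds make no assumption on running time.
Let
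\[
\Gamma(n)=\exp\bigl((\ln n)^{2/3}(\ln\ln n)^{1/3}\bigr)=n^{o(1)}.
\]

\begin{theorem}\label{thm:upper}
For perfect matching maintenance, and for maximum matching under edge updates, there is a randomized online algorithm with
$\E[\ALG]\le 8n\ln(2n)\cdot\OPT$ on every input with $n$ vertices.
\end{theorem}

\begin{theorem}\label{thm:lower}
For every large even $n$, every randomized online algorithm for perfect matching maintenance on the complete graph $K_n$ has competitive ratio at least $n/\Gamma(n)^{O(1)}$.
The same bound holds for maximum matching under edge updates, even if the algorithm is compared with $\OPT+U$, where $U$ is the number of updates.
\end{theorem}

\begin{theorem}\label{thm:arrivals}
For every large $n$ there is a random sequence of at most $n$ vertex arrivals such that $\OPT\le2n$ always, while every randomized online algorithm that maintains a maximum matching has expected recourse at least $n^2/\Gamma(n)^{O(1)}$.
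\end{theorem}

\begin{theorem}\label{thm:bip}
Let $\varepsilon>0$.
In each of the three models, no randomized online algorithm is $O(n^{1/2-\varepsilon})$-competitive on bipartite graphs.
In the arrival model, vertices of both sides arrive.
\end{theorem}

\begin{corollary}\label{cor:main}
In each of the three models, the randomized competitive ratio on general graphs is $n^{1\pm o(1)}$.
\end{corollary}

\begin{proof}
Theorems~\ref{thm:upper} and~\ref{thm:lower} cover the first two models, and Theorem~\ref{thm:arrivals} is the lower bound for the third.
Under vertex arrivals, augmenting along any path costs less than $n$ whenever the size of a maximum matching grows, and every solution then pays at least $1$.
So this algorithm is $n$-competitive.
\end{proof}

Theorem~\ref{thm:lower} also limits approximation algorithms.
A $(1-\varepsilon)$-approximate matching in a graph with fewer than $2/\varepsilon$ vertices is a maximum matching.
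An algorithm that always holds one must therefore pay $(1/\varepsilon)^{1-o(1)}(\OPT+U)$ on some inputs, while $O(U/\varepsilon)$ is achievable~\cite{SS21}.
Table~\ref{tab:bounds} lists the bounds.
For bipartite graphs we do not determine the exponent.

\begin{table}[t]
\centering\small
\begin{tabular}{@{}lll@{}}
\hline
Problem & Previous bounds & This paper\\
\hline
perfect matching maintenance & $\Omega(\log n)$~\cite{FKL91}, $O(n^2\log n)$~\cite{BLS92} & $n^{1-o(1)}$, $O(n\log n)$\\
maximum matching, edge updates & the same & $n^{1-o(1)}$, $O(n\log n)$\\
maximum matching, vertex arrivals & $O(n)$ & $n^{1-o(1)}$\\
\hline
each of these, bipartite graphs & as above & not $O(n^{1/2-\varepsilon})$\\
\hline
\end{tabular}
\caption{Randomized competitive ratios with unlimited computation and an oblivious adversary.
The cited bounds are general results on paging and metrical task systems, specialized to matchings.}
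\label{tab:bounds}
\end{table}

\subsection{Techniques}\label{sec:techniques}

\paragraph{The algorithm.}
The algorithm keeps a weight on every matching.
A matching that incurs cost loses weight, and part of the lost weight goes to other matchings, in shares that decay exponentially with distance.
The algorithm holds a random matching whose law is the normalized weight.
This adapts the algorithm of Hwang~\cite{Hwa26} for generalized $k$-server on uniform metrics, which passes weight to neighboring configurations and builds on~\cite{BB00,GVW10}.
For costs in $\{0,\infty\}$, a ratio of the same order can be derived from the theorem on set requests in~\cite{Hwa26}.
We give a direct proof for arbitrary costs.

\paragraph{The lower bound for general graphs.}
A perfect matching can store a bit on a long path, and an algorithm that has guessed the bit wrongly pays the length of the path.
By itself this proves nothing, because the offline solution pays the same amount to store the bit.
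We let the offline solution store $n^{1-o(1)}$ bits at once, at total cost $O(n)$.
We then present these bits one at a time, and make each of them behave like the state of a path of length $n^{1-o(1)}$.

The bits are encoded so that each of them is the parity of each of many disjoint small sets of stored symbols.
Every symbol is stored on a \emph{wire}, and wires meet in cliques that enforce even parity, as in the reduction from $T$-joins to matchings~\cite{EJ73}.
To present a bit, we connect the wires of each of its sets in parallel and connect the sets in series (Figure~\ref{fig:cell}).
The result acts as one long wire that carries the bit, and flipping it requires a change in every set.

This is still not enough.
Rewiring for the next bit touches every wire, so it costs the offline solution as much as the flip costs the algorithm.
The main step is to apply the construction recursively to a tensor power of a small code.
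The long wires built at one level are the stored symbols of the next level.
Lengths multiply from level to level, while the number of wires to be reconnected shrinks.
If the bits are presented in lexicographic order, the large levels are rewired rarely and the small levels often, as in the rebuilding schedule of Bentley and Saxe~\cite{BS80}.
The offline solution then pays $n^{o(1)}$ per bit on average.

The small code is the classical code of functions that sum to zero on every line of an affine space; see~\cite{GKS13}.
Disjoint recovery sets and their recursive composition appear in batch codes~\cite{IKOS04}.
Hiding the offline solution in a set of well-separated configurations is the plan of the lower bounds for generalized $k$-server in~\cite{BJS19,Hwa26}.

\paragraph{The lower bound for bipartite graphs.}
Our parity gadgets contain triangles.
In bipartite graphs we use requests that forbid one pattern on a constant number of wires, and we draw these requests from the local tests of a code of Goldreich, Gur, and Komargodski~\cite{GGK19}.
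There is only one level.
Each wire is a path of length about $\sqrt n$, so that a flip costs the algorithm much more than a test costs the offline solution.

\subsection{Related work}

Chimani, Troost, and Wiedera~\cite{CTW20} give offline approximation algorithms for other objectives of multistage matching.
Bhattacharya et al.~\cite{BBLS23} prove an $\Omega(\sqrt n)$ lower bound for chasing general packing and covering constraints in $n$ variables without slack.
That bound comes from convex body chasing and does not concern matchings.
Solomon and Solomon~\cite{SS21} show that $\Omega(1/\varepsilon)$ changes per update are necessary for $(1-\varepsilon)$-approximate matchings; that bound is on the absolute recourse and makes no comparison with an offline solution.

\section{Preliminaries}\label{sec:prelim}

We identify a graph with its edge set.
Moving from a matching $M$ to a matching $M'$ costs $d(M,M')=|M\sd M'|$, which is at most $n$ on $n$ vertices.
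The three models are as follows.
\begin{itemize}
\item \emph{Perfect matching maintenance.}
A graph and a perfect matching $M_0$ are given.
At step $t$ the algorithm learns a cost $c_t(e)\in[0,\infty]$ for every edge, such that some perfect matching has finite cost.
It chooses a perfect matching $M_t$ and pays $\sum_{e\in M_t}c_t(e)+d(M_{t-1},M_t)$.
\item \emph{Edge updates.}
A graph on $n$ vertices and a maximum matching are given.
Each step inserts or deletes one edge, and the algorithm pays to move to a maximum matching of the new graph.
\item \emph{Vertex arrivals.}
The graph is initially empty.
Each step adds a vertex with its edges to earlier vertices, and the algorithm pays to move to a maximum matching of the new graph.
\end{itemize}
In~\cite{GTW14} a move costs $|M_t\setminus M_{t-1}|=d(M_{t-1},M_t)/2$.
Doubling all edge costs converts that convention into ours.

We write $\ALG$ for the cost of the algorithm and $\OPT$ for the least cost of a solution that knows the input in advance.
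An algorithm is \emph{$\gamma$-competitive} if $\E[\ALG]\le\gamma\cdot\OPT+c$ on every fixed input.
In the first two models $c$ may depend on the initial graph.
In the third, where the input has only $n$ steps, we take $c=0$.

\paragraph{Phases.}
All our lower bounds come from one kind of object.

\begin{definition}\label{def:phase}
An \emph{$(n,A,B)$-phase} is a finitely supported random sequence of graphs $G_0,\dots,G_T$ on the same $n$ vertices, together with perfect matchings $O_t\subseteq G_t$, with the following properties.
\begin{enumerate}[label=(P\arabic*),nosep]
\item $G_0=G_T$ is a fixed graph that consists of one perfect matching.
\item Always $\sum_{t=1}^T\bigl(|G_{t-1}\sd G_t|+d(O_{t-1},O_t)\bigr)\le B$.
\item Every randomized online algorithm that starts at $O_0$ and, on seeing $G_t$, moves to a perfect matching of $G_t$ has expected movement at least $A$.
\end{enumerate}
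The phase is \emph{bipartite} if all its graphs respect one fixed bipartition.
\end{definition}

\begin{lemma}\label{lem:reduce}
Suppose that an $(n,A,B)$-phase exists.
\begin{enumerate}[(a)]
\item Every algorithm for perfect matching maintenance on $K_n$ has competitive ratio at least $A/B$.
\item If an algorithm for edge updates on $n$ vertices satisfies $\E[\ALG]\le\gamma(\OPT+U)+c$ on every input with $U$ updates, then $\gamma\ge A/B$.
\item There is a random sequence of at most $2(n+B)$ vertex arrivals with $\OPT\le3(n+B)$ on which every algorithm has expected cost at least $A$.
\end{enumerate}
If the phase is bipartite, these statements hold on bipartite graphs, with $K_{n/2,n/2}$ in \textup{(a)}.
\end{lemma}

\begin{proof}
(a) At step $t$, give cost $0$ to the edges of $G_t$ and cost $\infty$ to the others.
Run $L$ independent phases in a row, which (P1) allows.
Then $\OPT\le LB$ by (P2), and the expected cost of the algorithm is at least $LA$ by (P3).
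Averaging the competitive guarantee over the input gives $LA\le\gamma LB+c$, and we let $L\to\infty$.

(b) Turn $G_{t-1}$ into $G_t$ by first inserting the new edges and then deleting the old ones.
The offline solution holds $O_{t-1}$ after each of these insertions and $O_t$ after each of these deletions.
So every intermediate graph has a perfect matching, and $\OPT+U\le LB$ over $L$ phases.
The matchings that the algorithm holds at the graphs $G_t$ form an online strategy as in (P3), and by the triangle inequality the algorithm pays at least the movement of this strategy.
We conclude as in (a).

(c) We simulate one phase of the update sequence of (b), representing each edge $uv$ by a path $u,x,y,v$ with two new inner vertices.
First the paths for the edges of $G_0$ arrive, each in its own order $u,x,y,v$.
To insert $uv$, a vertex $x$ adjacent to $u$ arrives, followed by a vertex $y$ adjacent to $x$ and $v$.
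To delete $uv$, a vertex $x'$ adjacent only to $x$ arrives, followed by a vertex $y'$ adjacent only to $y$.
This uses at most $2n+2B$ vertices and preserves bipartiteness.

After each update, a perfect matching contains $xx'$ and $yy'$ for every deleted path, and either $xy$ or both $ux$ and $yv$ for every other path.
The paths of the last kind form a perfect matching of the simulated graph.
Each change to the simulated matching changes an edge $ux$, so the algorithm has expected cost at least $A$.

The offline solution represents the one from (b), which does not use an edge at the moment when it is inserted or deleted.
It can therefore leave the first new vertex of each update uncovered and cover both when the second arrives, with at most three changes.
It covers all vertices but at most one at all times, so its matching is maximum.
It pays $n$ for the initial paths, at most $3$ per update, and at most $3$ per change of the simulated matching, for a total of at most $n+3B$.
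\end{proof}

In (a), the cost $\infty$ can be replaced by $2n$: instead of using an edge of cost $2n$, an algorithm can move to a perfect matching of $G_t$ and back.

\section{An \texorpdfstring{$O(n\log n)$}{O(n log n)}-competitive algorithm}\label{sec:upper}

Let $\cX$ be a set of matchings on $n\ge2$ vertices that contains $M_0$.
We allow a request to be any function $c:\cX\to[0,\infty]$ with a finite minimum $c_{\min}$; the algorithm moves to some $M\in\cX$ and pays $c(M)$.
This includes perfect matching maintenance.
It also includes edge updates, where $\cX$ is the set of all matchings of $K_n$, and $c$ is $0$ on the maximum matchings of the current graph and $\infty$ elsewhere.

\subsection{The weight update}

Given a request $c$, let $\bar c(M)=\min\{c(M),c_{\min}+2n\}$.
Choose a positive integer $R$ large enough that $\ell(M):=\bar c(M)/(Rn)\le\frac12$ for all $M$, and process the request in $R$ identical \emph{steps} with loss $\ell$.

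Let $\alpha=(2n)^{-2}$.
Initially $M_0$ has weight $1$ and all other matchings have weight $0$.
A step replaces the weights $\phi$ by
\begin{equation}\label{eq:update}
\phi'(M)=(1-\ell(M))\,\phi(M)+\sum_{M'\ne M}\alpha^{d(M,M')}\,\ell(M')\,\phi(M').
\end{equation}
Write $\Phi=\sum_M\phi(M)$ and $\mu=\phi/\Phi$, define $\Phi'$ and $\mu'$ likewise, and let $\lambda=\sum_M\mu(M)\ell(M)$.
At most $n^{2j}$ matchings lie at distance $j$ from a given one, so $\sum_{M\ne M'}\alpha^{d(M,M')}\le\sum_{j\ge1}4^{-j}<\frac12$.
Hence
\begin{equation}\label{eq:mass}
0<\Phi'\le(1-\lambda/2)\,\Phi .
\end{equation}

\subsection{The algorithm}

The algorithm simulates a matching $Y$, initially $M_0$.
In a step, $Y$ first pays $n\ell(Y)$.
Then, with probability $\ell(Y)$, it moves to a fresh sample from
\[
\nu(M)=\bigl(\mu'(M)-(1-\ell(M))\,\mu(M)\bigr)/\lambda ,
\]
and otherwise it stays.
If $\lambda>0$, then $\nu$ is nonnegative by \eqref{eq:update} and \eqref{eq:mass}, and it sums to $1$.
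If $\lambda=0$, the weights do not change and $Y$ stays.

Among the $R$ matchings at which $Y$ pays during a request, let $Y^*$ minimize $\bar c$, as in~\cite{BLS92}.
The algorithm serves the request at $Y^*$ if $\bar c(Y^*)=c(Y^*)$, and at a minimizer of $c$ otherwise.

\begin{lemma}\label{lem:follow}
Before every step, $Y$ has distribution $\mu$.
Its expected payment and movement in the step total at most $4n\ln(\Phi/\Phi')$.
\end{lemma}

\begin{proof}
If $Y$ has distribution $\mu$ before a step, then afterwards it has distribution $(1-\ell)\mu+\lambda\nu=\mu'$.
Its expected payment is $n\lambda$, and with probability $\lambda$ it moves a distance of at most $n$.
By \eqref{eq:mass}, $2n\lambda\le4n\ln(\Phi/\Phi')$.
\end{proof}

\begin{lemma}\label{lem:weight}
If an offline solution starts at $M_0$, moves a total distance $S$, and pays $H$ for the requests, then the final total weight is at least $\alpha^S4^{-H/n}$.
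\end{lemma}

\begin{proof}
For $O\in\cX$ let $\psi(O)=\sum_M\alpha^{d(M,O)}\phi(M)$, so that $\phi(O)\le\psi(O)\le\Phi$ and initially $\psi(M_0)=1$.
The triangle inequality gives $\psi(O')\ge\alpha^{d(O,O')}\psi(O)$.
In a step, keep the sum in \eqref{eq:update} for $M=O$ and drop it for all other $M$.
This gives
\[
\psi'(O)\ge\sum_M\alpha^{d(M,O)}(1-\ell(M))\phi(M)+\sum_{M\ne O}\alpha^{d(M,O)}\ell(M)\phi(M)=\psi(O)-\ell(O)\phi(O).
\]
So $\psi'(O)\ge(1-\ell(O))\psi(O)\ge4^{-\ell(O)}\psi(O)$, because $\ell(O)\le\frac12$.
Over a whole request, $\psi(O)$ keeps at least the fraction $4^{-c(O)/n}$ of its value.
The lemma follows by evaluating $\psi$ along the offline solution.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
During a request, $Y$ pays at least $\bar c(Y^*)$.
If the algorithm serves the request at a minimizer of $c$ instead of $Y^*$, it pays $\bar c(Y^*)-2n$, and the detour from $Y^*$ and back has length at most $2n$.
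By the triangle inequality, $\ALG$ is therefore at most the total payment and movement of $Y$.
Lemmas~\ref{lem:follow} and~\ref{lem:weight}, applied to an optimal solution, give
\[
\E[\ALG]\le4n\bigl(2S\ln(2n)+(H/n)\ln4\bigr)\le8n\ln(2n)\,(S+H).\qedhere
\]
\end{proof}

\section{An \texorpdfstring{$n^{1-o(1)}$}{almost linear} lower bound for general graphs}\label{sec:lower}

Section~\ref{sec:code} defines the code, and Section~\ref{sec:wiring} builds a graph for each message bit.
Section~\ref{sec:far} shows that the two values of the bit force distant matchings, and Section~\ref{sec:offline} bounds the movement of the offline solution.
Section~\ref{sec:adversary} combines these bounds into a phase.

Fix integers $m\ge2$ and $r\ge1$ and a power of two $q\ge2m^m$.
Let
\[
P=\F_q^m,\qquad p=|P|=q^m,\qquad k=\frac{p-1}{q-1}\ge q^{m-1}.
\]
Each point $i\in P$ lies on $k$ affine lines.
Removing $i$ from these lines gives sets $\Lambda_1(i),\dots,\Lambda_k(i)$ of size $q-1$ that partition $P\setminus\{i\}$.

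\subsection{The code}\label{sec:code}

Let $C$ be the space of functions $g:P\to\F_2$ that sum to zero on every affine line.

\begin{lemma}\label{lem:dim}
$\dim C\ge q^{m-1}$.
\end{lemma}

\begin{proof}
The conditions form a linear system over $\F_2$, and its rank is the same over the extension $\F_q$.
So we may count $\F_q$-valued solutions.
We have $\sum_{a\in\F_q}a^j=0$ for $0\le j\le q-2$, and hence every polynomial of total degree at most $q-2$ sums to zero on every line.
The monomials whose exponents are all at most $(q-2)/m$ have such a degree and are linearly independent as functions on $P$.
Their number is
\[
\Bigl(\Bigl\lfloor\frac{q-2}m\Bigr\rfloor+1\Bigr)^m\ge\Bigl(\frac{q-1}m\Bigr)^m\ge\frac{q^m(1-m/q)}{m^m}\ge\frac{q^m}{2m^m}\ge q^{m-1}.\qedhere
\]
\end{proof}

By Lemma~\ref{lem:dim}, there are a set $I\subseteq P$ of size $q^{m-1}$ and functions $g_i\in C$ for $i\in I$ such that $g_i(i)=1$ and $g_i$ vanishes on the rest of $I$.
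A \emph{message} is a family $b$ of bits $b_{\mathbf i}$ indexed by the tuples $\mathbf i=(i_1,\dots,i_r)\in I^r$.
Its encoding is the function $z:P^r\to\F_2$ given by
\[
z(u_1,\dots,u_r)=\sum_{\mathbf i\in I^r}b_{\mathbf i}\,g_{i_1}(u_1)\cdots g_{i_r}(u_r).
\]
Then $z(\mathbf i)=b_{\mathbf i}$ for $\mathbf i\in I^r$, and $z$ lies in $C$ as a function of each single argument.
Thus for all $1\le j\le r$, $u\in P^{r-j}$ and $1\le h\le k$,
\begin{equation}\label{eq:recover}
\sum_{a\in\Lambda_h(i_j)}z(i_1,\dots,i_{j-1},a,u)=z(i_1,\dots,i_j,u).
\end{equation}

\subsection{Wires and cells}\label{sec:wiring}

A \emph{wire} is a pair of vertices, its \emph{ends}, joined by a \emph{wire edge}.
Different wires share no vertices.
For every $0\le j\le r$ and $u\in P^{r-j}$ there is a \emph{cell} $(j,u)$ of \emph{level} $j$, which has a left and a right \emph{terminal}.
\begin{itemize}
\item A cell of level $0$ consists of one wire, and its terminals are the ends of that wire.
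\item A cell $(j,u)$ of level $j\ge1$ consists of two wires, its left and right \emph{lead}.
One end of each lead is the terminal on that side, and the other is the \emph{inner end} of the lead.
The \emph{children} of the cell are the cells $(j-1,(a,u))$ for $a\in P$; we call this one \emph{child $a$}.
\end{itemize}
The vertices of all our graphs are the ends of these wires.
Let $s^-$ and $s^+$ be the left and right terminal of the only cell of level $r$.

For $\mathbf i\in I^r$ we group the other vertices into \emph{junctions}, as in Figure~\ref{fig:cell}.
Every cell of level $j\ge1$ has $k+1$ junctions $V_0,\dots,V_k$, which we say have level $j$.
\begin{enumerate}[(1)]
\item For $1\le h\le k$ and $a\in\Lambda_h(i_j)$, the left terminal of child $a$ lies in $V_{h-1}$ and its right terminal lies in $V_h$.
\item Both terminals of child $i_j$ lie in $V_0$.
\item The inner end of the left lead lies in $V_0$, and that of the right lead lies in $V_k$.
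\end{enumerate}
Every vertex other than $s^-$ and $s^+$ lies in exactly one junction.
A junction has at most $2q$ vertices, and the junctions of level $j$ depend only on $i_j$.

Let $G^0_{\mathbf i}$ be the simple graph formed by all wire edges and a clique on every junction.
Let $G^1_{\mathbf i}$ be obtained from $G^0_{\mathbf i}$ by deleting the wire edge at $s^-$ and adding the edge $s^-s^+$.
Both graphs have maximum degree at most $2q$, and neither depends on the message.

\begin{figure}[t]
\centering
\begin{tikzpicture}[
  jn/.style={circle,draw,minimum size=8mm,inner sep=0pt,font=\small},
  ch/.style={rectangle,draw,fill=black!12,minimum width=7mm,minimum height=3mm,inner sep=0pt}]
  \foreach \h in {0,1,2,3} { \node[jn] (V\h) at (2.8*\h,0) {$V_{\h}$}; }
  \foreach \h/\g in {0/1,1/2,2/3} {
    \foreach \y in {-0.7,0,0.7} {
      \node[ch] (c) at (2.8*\h+1.4,\y) {};
      \draw (V\h) -- (c.west);
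      \draw (c.east) -- (V\g);
    }
    \node[font=\small] at (2.8*\h+1.4,-1.25) {$\Lambda_{\g}(i_j)$};
  }
  \node[ch] (idle) at (0,1.2) {};
  \draw (V0) -- (idle.west);
  \draw (V0) -- (idle.east);
  \node[font=\small] at (0,1.65) {child $i_j$};
  \draw[very thick] (-2,0) -- (V0) node[midway,above,font=\small] {lead};
  \draw[very thick] (V3) -- (10.4,0) node[midway,above,font=\small] {lead};
  \fill (-2,0) circle (2pt);
  \fill (10.4,0) circle (2pt);
\end{tikzpicture}
\caption{A cell of level $j$, drawn with three lines.
Boxes are children, circles are junctions, and the two dots are the terminals.
The children on each line through $i_j$ are connected in parallel, and the lines in series.
In the offline solution, the values of every parallel group sum to the value of the cell.}
\label{fig:cell}
\end{figure}

\subsection{The two values of a bit are far apart}\label{sec:far}

\begin{lemma}\label{lem:far}
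If $M^0$ is a perfect matching of $G^0_{\mathbf i}$ and $M^1$ is a perfect matching of $G^1_{\mathbf i}$, then $d(M^0,M^1)\ge k^r$.
\end{lemma}

\begin{proof}
We claim that every cell of level $j$ has a \emph{height function}.
This is a function on the vertices of the cell and its descendants that is $0$ at the left terminal and $k^j$ at the right terminal, is constant on each junction of these cells, and changes by at most $1$ along each of their wires.
For $j=0$ this is clear.
For $j\ge1$, take the height function of each child $a\in\Lambda_h(i_j)$ and add $(h-1)k^{j-1}$ to it.
Give height $0$ to the left lead and to child $i_j$ with all its descendants, and give height $k^j$ to the right lead.
Then every vertex of $V_h$ has height $hk^{j-1}$, which proves the claim.
For $j=r$ it shows that every path from $s^-$ to $s^+$ in $G^0_{\mathbf i}$ has at least $k^r$ edges.

The only neighbor of $s^-$ in $G^1_{\mathbf i}$ is $s^+$, so $s^-s^+\in M^1\setminus M^0$.
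The set $M^0\sd M^1$ is a disjoint union of cycles, and one of them contains $s^-s^+$.
The rest of this cycle is a path from $s^-$ to $s^+$ in $G^0_{\mathbf i}$.
\end{proof}

\subsection{The offline solution}\label{sec:offline}

Fix a message $b$ with encoding $z$, and write $G_{\mathbf i}=G^{b_{\mathbf i}}_{\mathbf i}$.
For $\mathbf i\in I^r$, give the cell $(j,u)$, its wires, and their ends the \emph{value} $z(i_1,\dots,i_j,u)$.
The cell of level $r$ has value $b_{\mathbf i}$.

\begin{lemma}\label{lem:even}
Every junction contains an even number of vertices of value $1$.
\end{lemma}

\begin{proof}
Consider a cell of level $j\ge1$ with value $v$.
By \eqref{eq:recover}, the values of the children in each $\Lambda_h(i_j)$ sum to $v$ in $\F_2$.
A junction $V_h$ with $0<h<k$ meets two such groups.
Each of $V_0$ and $V_k$ meets one such group and one lead, which has value $v$.
The two terminals of child $i_j$ have equal values.
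So the values in every junction sum to $v+v=0$.
\end{proof}

Fix an order of all vertices, and define a matching $O_{\mathbf i}$ as follows.
It contains the wire edge of every wire of value $0$.
In every junction it pairs up the vertices of value $1$ consecutively in the fixed order.
If $b_{\mathbf i}=1$, it also contains $s^-s^+$.
By Lemma~\ref{lem:even}, $O_{\mathbf i}$ is a perfect matching of $G_{\mathbf i}$.

For $1\le j\le r$, let $W_j$ consist of the terminals of the cells of level $j-1$ and all vertices of the cells of level at least $j$.
Then $W_1$ is the whole vertex set, and since $p\ge4$,
\begin{equation}\label{eq:W}
|W_j|=2p^{r-j+1}+4\sum_{j'=j}^rp^{r-j'}\le4p^{r-j+1}.
\end{equation}

\begin{lemma}\label{lem:rewire}
If $\mathbf i,\mathbf i'\in I^r$ agree in their first $j-1$ coordinates, then
\[
|G_{\mathbf i}\sd G_{\mathbf i'}|+d(O_{\mathbf i},O_{\mathbf i'})\le12qp^{r-j+1}.
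\]
\end{lemma}

\begin{proof}
A vertex outside $W_j$ belongs to a cell of level less than $j$ and lies in a junction of level less than $j$.
This junction is the same for $\mathbf i$ and $\mathbf i'$.
All its vertices belong to cells of level less than $j$, whose values depend only on the first $j-1$ coordinates.
So the vertex has the same neighbors in both graphs and the same partner in both matchings.
Hence every edge that changes has both endpoints in $W_j$.
Each graph has at most $q|W_j|$ such edges and each matching has at most $|W_j|/2$.
The sum is therefore at most $(2q+1)|W_j|$, and \eqref{eq:W} applies.
\end{proof}

\subsection{The adversary}\label{sec:adversary}

\begin{lemma}\label{lem:phase}
For every even $n\ge4p^r$ there is an $(n,A,B)$-phase with
\[
A=\frac{p^{2r}}{4q^{2r}}\qquad\text{and}\qquad B=24\,q\,r\,p^{r+1}.
\]
\end{lemma}

\begin{proof}
The construction uses an even number $|W_1|\le4p^r$ of vertices.
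We pair up the remaining vertices by isolated edges that belong to all graphs and matchings, and ignore them.
Let $G_0$ be a fixed pairing of $W_1$.
The adversary draws a uniformly random message $b$.
After $G_0$ it presents the graphs $G_{\mathbf i}$ in lexicographic order of $\mathbf i\in I^r$, and then $G_0$ again.
The offline matchings are the $O_{\mathbf i}$.
So (P1) holds.

For (P2), say that a step has type $j$ if $j$ is the first coordinate in which $\mathbf i$ changes, and give type $1$ to the step from $G_0$.
At most $|I|^j\le p^j$ steps have type $j$.
Each contributes at most $12qp^{r-j+1}$, by Lemma~\ref{lem:rewire}; for the step from $G_0$, the count in that proof applies with $W_1$.
The return to $G_0$ likewise contributes at most $12qp^r$.
The total is at most $12qrp^{r+1}+12qp^r\le B$.

For (P3), let $M$ be the matching of the algorithm just before it sees $G_{\mathbf i}$.
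The earlier graphs depend only on earlier bits of the message, so $b_{\mathbf i}$ is uniform and independent of $M$.
By Lemma~\ref{lem:far} and the triangle inequality, at most one of $G^0_{\mathbf i}$ and $G^1_{\mathbf i}$ has a perfect matching at distance less than $k^r/2$ from $M$.
The expected movement in this step is therefore at least $k^r/4$.
Summing over the steps gives at least $|I|^rk^r/4\ge q^{2(m-1)r}/4=A$.
\end{proof}

\begin{lemma}\label{lem:params}
There is a constant $c_0$ such that for every large even $n$ there is an $(n,A,B)$-phase with $A\ge n^2/\Gamma(n)^{c_0}$ and $B\le n\,\Gamma(n)^{c_0}$.
\end{lemma}

\begin{proof}
Let $m=\lceil(\ln n/\ln\ln n)^{1/3}\rceil$, let $q$ be the least power of two with $q\ge2m^m$, and let $r$ be the largest integer with $4p^r\le n$.
Then $\ln p=\Theta(m^2\ln m)=\Theta(\ln\Gamma(n))$, and $1\le r\le\ln n/\ln p=O(m)$.
So each of $p$, $q$, $r$ and $q^{2r}=p^{2r/m}$ is at most $\Gamma(n)^{O(1)}$.
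Since $n/(4p)<p^r\le n$, the claim follows from Lemma~\ref{lem:phase}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Apply Lemma~\ref{lem:reduce}(a,b) to the phase of Lemma~\ref{lem:params}, which has $A/B\ge n/\Gamma(n)^{2c_0}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arrivals}]
Let $n'$ be the largest even integer with $n'\le n/(4\Gamma(n)^{c_0})$, and take the $(n',A,B)$-phase of Lemma~\ref{lem:params}.
Then $n'+B\le n/2$ and $A\ge n^2/\Gamma(n)^{O(1)}$.
Lemma~\ref{lem:reduce}(c) gives at most $n$ arrivals with $\OPT\le3n/2$, on which every algorithm has expected cost at least $A$.
\end{proof}

\section{An \texorpdfstring{$n^{1/2-\varepsilon}$}{almost square root} lower bound for bipartite graphs}\label{sec:bip}

This section uses one outside result: there are codes of nearly linear length that are locally testable and, in the relaxed sense of Ben-Sasson et al.~\cite{BGH06}, locally decodable.
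Distances between words are Hamming distances.

\begin{theorem}[Goldreich, Gur, and Komargodski~\cite{GGK19}]\label{thm:ggk}
For every $\varepsilon>0$ there are constants $w,\delta,\eta>0$ such that, for infinitely many $K$, there is a map $\Enc:\{0,1\}^K\to\{0,1\}^N$ with $N=O(K^{1+\varepsilon})$ whose codewords are pairwise at distance more than $2\delta N$.
It has a randomized tester and a randomized decoder, each reading at most $w$ positions of a given word, with the following properties.
\begin{enumerate}[(i)]
\item The tester always accepts a codeword.
It rejects a word at distance more than $\delta N/2$ from all codewords with probability at least $\eta$.
\item Given $i\in[K]$ and the word $\Enc(x)$, the decoder always outputs $x_i$.
Given $i$ and a word within distance $\delta N$ of $\Enc(x)$, it outputs $x_i$ or a failure symbol with probability at least $2/3$.
\end{enumerate}
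\end{theorem}

After replacing $w$ by $2^w$, we may assume that the coins of the tester or decoder determine a set of exactly $w$ positions that it reads.
In this section, constants may depend on $\varepsilon$.

\subsection{Requests that forbid one pattern}

For every position $j\in[N]$, take a path with $2K$ edges and endpoints $e_j^0$ and $e_j^1$, and one more vertex $\rho_j$, a \emph{reader}.
This makes $n=N(2K+2)$ vertices.
All our graphs consist of the paths and of edges between readers and endpoints, so they respect one bipartition.

A perfect matching matches the $2K-1$ inner vertices of each path along that path.
So exactly one endpoint $e_j^{y_j}$ of path $j$ is matched to a reader, and $y_j$ determines the matching on the path.
We call $y\in\{0,1\}^N$ the \emph{word} of the matching.
Flipping one bit of the word changes $2K$ edges.

The \emph{default graph} joins each $\rho_j$ to $e_j^0$ and $e_j^1$, and it admits every word.
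For a set $Q\subseteq[N]$ of size $w$ and a pattern $\pi\in\{0,1\}^Q$, the graph $G(Q,\pi)$ differs from the default graph only at the readers $\rho_j$ with $j\in Q$.
The first of these readers is joined to the endpoints $e_j^{1-\pi_j}$ with $j\in Q$.
The others are joined to all endpoints of the paths in $Q$.

\begin{lemma}\label{lem:pattern}
The graph $G(Q,\pi)$ has a perfect matching with word $y$ if and only if $y|_Q\ne\pi$.
\end{lemma}

\begin{proof}
Each reader outside $Q$ is matched to its own path.
The first reader in $Q$ can be matched if and only if $y_j=1-\pi_j$ for some $j\in Q$.
The other $w-1$ readers can then cover the remaining $w-1$ endpoints.
\end{proof}

\subsection{The adversary}

A \emph{check} for $i\in[K]$ and $\beta\in\{0,1\}$ is the following random graph.
Choose the tester or the decoder with probability $1/2$ each, and draw its coins.
Let $Q$ be the set of positions that it reads, and draw $\pi\in\{0,1\}^Q$ uniformly.
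If, on reading $\pi$, the tester rejects or the decoder for $i$ does not output $\beta$, the check is $G(Q,\pi)$.
Otherwise it is the default graph.
A check \emph{excludes} a word if it has no perfect matching with that word.
By Theorem~\ref{thm:ggk} and Lemma~\ref{lem:pattern}, a check for $(i,x_i)$ never excludes $\Enc(x)$.

\begin{lemma}\label{lem:ball}
Let $\theta=2^{-w-1}\min\{\eta,2/3\}$.
For every word $y^0$ and every $i\in[K]$ there is a bit $\beta$ such that each word within distance $\delta N/2$ of $y^0$ is excluded by a check for $(i,\beta)$ with probability at least $\theta$.
\end{lemma}

\begin{proof}
At most one codeword $\Enc(x')$ lies within distance $\delta N$ of $y^0$.
Let $\beta=1-x'_i$ if there is one, and choose $\beta$ arbitrarily otherwise.
Let $y$ be within distance $\delta N/2$ of $y^0$.
If $y$ is at distance more than $\delta N/2$ from all codewords, the tester rejects it with probability at least $\eta$.
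Otherwise $y$ is within distance $\delta N/2$ of a codeword, which must be $\Enc(x')$, and with probability at least $2/3$ the decoder does not output $\beta$.
The relevant procedure is chosen with probability $1/2$, and $\pi=y|_Q$ with probability $2^{-w}$.
\end{proof}

\begin{lemma}\label{lem:bipphase}
There is a bipartite $(n,A,B)$-phase with $A=\Omega(NK^2)$ and $B=O(NK)$.
\end{lemma}

\begin{proof}
Let $G_0$ be a fixed perfect matching of the default graph.
The adversary draws $x\in\{0,1\}^K$ uniformly and, after $G_0$, presents the default graph.
For $i=1,\dots,K$ it then presents a \emph{block} of $N$ independent checks for $(i,x_i)$.
It ends with $G_0$.

The offline solution keeps the word $\Enc(x)$ between the two occurrences of $G_0$.
The first and last steps change $O(n)$ edges.
Every other step involves at most $2w$ readers and changes $O(1)$ edges of the graph and of the matching.
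So (P2) holds with $B=O(n+NK)=O(NK)$.

Let $y^0$ be the word of the algorithm at the start of block $i$.
The earlier graphs are independent of $x_i$, so with probability $1/2$ the bit $x_i$ equals the bit $\beta$ that Lemma~\ref{lem:ball} gives for $y^0$.
Condition on this event and on the past.
Let $F$ be the number of bit flips that the algorithm makes during the block, and let $\sigma$ be the probability that its word leaves the ball of radius $\delta N/2$ around $y^0$ during the block.
Then $\E[F]\ge\sigma\delta N/2$.
Before each check the word lies in the ball with probability at least $1-\sigma$, and in that case the check forces a flip with probability at least $\theta$.
So also $\E[F]\ge(1-\sigma)\theta N$.
One of $\sigma$ and $1-\sigma$ is at least $1/2$, and hence $\E[F]=\Omega(N)$.
Each flip costs at least $2K$ and there are $K$ blocks, which proves (P3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bip}]
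Apply Lemma~\ref{lem:reduce} to the phase of Lemma~\ref{lem:bipphase}.
Since $n+B=O(NK)$, in each model we get inputs with $O(K^{2+\varepsilon})$ vertices that force a ratio of $\Omega(K)$, for infinitely many $K$.
The theorem follows because $1/(2+\varepsilon)>1/2-\varepsilon$.
\end{proof}

\section{Concluding remarks}

On general graphs, the randomized competitive ratio of keeping an exact matching is $n^{1\pm o(1)}$, whether the costs change, the edges change, or the vertices arrive.
Given the whole input, the offline solution of Section~\ref{sec:lower} can be computed in polynomial time, so this bound is independent of the offline hardness in~\cite{GTW14}.
Two gaps remain.
The factor $\Gamma(n)^{O(1)}$ comes from balancing the size of the small code against its rate and the size of its recovery sets, and we do not know whether the true ratio is $n$ up to logarithmic factors.
For bipartite graphs the exponent lies between $1/2$ and $1$.
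Our recursion passes parities from one level to the next through cliques, and we do not know whether bipartite graphs admit a substitute.

\section*{AI usage disclosure}

This paper, including its proofs, was written by an AI model.

\end{document}
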